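\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\s}{\mathbf s}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Close packings and crystallization of lattice hard spheres of large diameter in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hard spheres of diameter $D$ whose centers lie on a three-dimensional lattice, such as $\Z^3$.
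For every sufficiently large $D$, we solve the packing problem and prove that the model crystallizes at high fugacity.
The maximal density is attained by a sublattice, and every periodic close packing is a restacking of the layers of such a sublattice.
On $\Z^3$, the close packings were previously known only for $D^2\le12$ and for $D^2=2q^2$ with $q$ an integer.
Our results answer questions of Mazel, Stuhl and Suhov for all but finitely many of the remaining models.
The main tool is a local density, built from Hales' inequality, whose dip is linear in the distortion of the packing.
Since there may be infinitely many close packings, we pass to finite fugacity by a multi-scale version of Pirogov-Sinai theory.
\end{abstract}

\tableofcontents

\section{Introduction}

Hard spheres are the simplest particles that are expected to freeze.
Simulations have exhibited their solid phase since the 1950s \cite{AW57}, but its existence in $\R^3$ is unproved, and even the densest packing was only identified by the computer-assisted work of Hales and Ferguson \cite{Ha05,FH}.
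A classical way to approach the problem is to confine the centers to a lattice \cite{GF65}.
The ratio $D$ of the diameter to the lattice spacing then measures how fine the discretization is.
This removes the continuous symmetry, but it brings in arithmetic: the optimal packing of the continuum rarely fits on the lattice, and one must first find what replaces it.

In two dimensions, this program was carried out by Mazel, Stuhl and Suhov \cite{MSS19,MSS20}.
On $\Z^2$, the close packings are built from lattice triangles of minimal area, and the model crystallizes unless $D$ is one of finitely many sliding values (see also \cite{Kr19}).
Much less is known on $\Z^3$.
The same authors \cite{MSS21,MSS23} found the close packings for $D^2\le12$, and for $D^2=2q^2$, which is when an undistorted face-centered cubic (FCC) lattice fits.
They constructed crystalline phases for $D^2=2,3,5,8,9,10,12$ and for $D^2=2q^2$ with $3\nmid q$.
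They describe the other diameters as wide open.
In particular, they ask whether a periodic close packing always exists, whether it can be taken to be a sublattice, for which $D$ there is sliding, and whether a Peierls bound holds otherwise \cite[Questions 1, 2, 4, 7]{MSS23}.

We treat all sufficiently large $D$, on every three-dimensional lattice.
We show that the answers to the first, second and last of these questions are positive, so that sliding is confined to a bounded range of diameters.
We also prove that the model has a crystalline phase.
\bigskip

Our starting point is the work of He and Jauslin \cite{HJ24}, which extends \cite{JL18} to particles that do not tile space.
Their idea is to share the volume among the particles, so that each has a \emph{local density}, and to show that every defect forces a dip in the local density within a bounded distance.
This yields a Peierls condition, and Pirogov-Sinai theory \cite{PS75,Za84} then yields crystallization.
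More general rules for sharing the volume are allowed in \cite{He26}.
Two obstacles arise for lattice spheres.
First, no suitable local density was known for general $D$.
Voronoi cells fail already in the continuum, and Hales' score, which is used in \cite{MSS21}, is sharp only when $D^2=2q^2$.
Second, there can be infinitely many close packings.

To overcome the first obstacle, we compare two scales.
In units where the diameter is $1$, the mesh of the lattice is of order $h=1/D$.
By equidistribution, some sublattice wastes only $o(h)$ of volume per particle relative to the continuum optimum.
On the other hand, we construct a local density whose dip is \emph{linear} in the distortion of the packing.
A distortion that is much smaller than the mesh must be exactly affine, because second differences of positions are lattice vectors.
Any other distortion thus costs a multiple of $h$, which is more than it could gain.

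The second obstacle is that layers can be stacked in two ways.
The theory of Bricmont and Slawny \cite{BS89} requires the excitations of low order to select finitely many stackings, and for large $D$ these excitations are not known.
We follow instead the strategy of Holick\'y and Zahradn\'ik \cite{HZ98} for layered spin systems: defects are summed out in order of size, and the stable phase is found by solving a one-dimensional problem.
We give a complete proof, since our layers can lie in several directions, and different directions can be joined through defect-free regions.
The decomposition of defects into isolated groups at growing scales is in the tradition of \cite{FS81,DRS12}.
\bigskip

Section \ref{sec:model} defines the model and states the results.
Section \ref{sec:density} constructs the local density, and Section \ref{sec:peierls} derives the Peierls condition from it.
Section \ref{sec:GFc} defines the contours, and Section \ref{sec:high} proves crystallization.
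Section \ref{sec:examples} specializes to $\Z^3$.

\section{Model and main result}\label{sec:model}

Let $\LL\subset\R^3$ be a lattice, that is, a discrete subgroup of rank three, and let $D>0$.
We rescale so that the spheres have diameter $1$, and set
\begin{equation}
h:=1/D,\qquad L:=h\LL .
\end{equation}
We always take $D$ large enough that every point of space is within distance $1$ of $L$.
The closed ball of center $x$ and radius $r$ is $B(x,r)$.

A \emph{packing} is a set of points of $\R^3$, called particles, with mutual distances at least $1$.
It is \emph{saturated} if every point of space is at distance less than $1$ from it.
Two distinct particles are \emph{in contact} if their distance is less than $1.1$.
A \emph{configuration} is a packing contained in $L$, and $\Omega$ is the set of configurations, with the product topology.
For a periodic packing, $Q$ denotes a fundamental cell of a rank-three lattice of periods.

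A \emph{Gibbs measure} at fugacity $z>0$ is a probability measure on $\Omega$ such that, for every finite $W\subset L$, the conditional law of $X\cap W$ given $X\setminus W$ is proportional to $z^{\abs{X\cap W}}$ on the allowed choices.

\subsection{Stackings}

A \emph{Barlow packing} is a stack of unit triangular lattices, each resting in the hollows of the one below.
The FCC and hexagonal close packings (HCP) are examples.
Its volume per particle is $v_*:=1/\sqrt2$.
Its Delaunay cells are regular unit tetrahedra and octahedra, of which eight and six, respectively, meet at each particle.
Our close packings will be slight affine distortions of Barlow packings.

\begin{definition}[tight tetrahedron]
Let $\kappa_0>0$ be a small constant depending only on $\LL$.
A tetrahedron is \emph{tight} if its vertices are in $L$ and its edges have lengths in $[1,1+\kappa_0h]$.
Its \emph{covolume} is six times its volume.
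A \emph{layer lattice} is a rank-two lattice $M$ generated by the edges of a face of a tight tetrahedron.
We fix a positive side for the plane of each $M$.
An \emph{offset} of $M$ is a coset $t+M$, where $t$ points to the positive side and joins a vertex of such a face to the opposite vertex.
The set of offsets is $T_M$.
\end{definition}

\begin{lemma}\label{lem:tight}
\begin{enumerate}
\item For every $\kappa>0$ and all small enough $h$, there is a tetrahedron with vertices in $L$ and edge lengths in $[1,1+\kappa h]$.
\item If $\kappa_0$ is small enough, then $\abs{T_M}\le2$. If $\abs{T_M}=2$ and $\{0,a,b\}$ is a face generating $M$, the offsets have representatives that differ by $\frac23(a+b)$.
\end{enumerate}
\end{lemma}

The proof is in \S\ref{sec:useful}.
Let $v_h$ be the smallest covolume of a tight tetrahedron.
By the first item, $v_h\le v_*+o(h)$.

\begin{definition}[stacking and ground state]
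A \emph{stacking} is a set
\begin{equation}
\omega=\bigcup_{j\in\Z}(p_j+M),\qquad p_j\in L,\qquad s_j:=p_{j+1}-p_j+M\in T_M .
\end{equation}
By Lemma \ref{lem:tight}, it is the image of a Barlow packing under an affine map that is within $O(h)$ of an isometry.
Its contacts are edges of tight tetrahedra, so $\omega\in\Omega$.
All of its tetrahedral cells have the same covolume $v(\omega)$, which is its volume per particle.
We call $\omega$ a \emph{ground state} if $v(\omega)=v_h$, and write $\mathcal G$ for the set of ground states.
\end{definition}

There are finitely many layer lattices, and $\mathcal G$ is compact, but it may be uncountable.

A particle of layer $j$ is \emph{twinned} if $s_{j-1}\ne s_j$.
This can be read off from its twelve contact vectors.
They are centrally symmetric for an untwinned particle.
For a twinned one, exactly six come in opposite pairs, and these generate $M$.
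A stacking without twinned particles is a translate of a sublattice of $L$, and can be described with four different layer lattices.
Any other stacking has only one.

\begin{definition}[correctness]
A site $x\in L$ is \emph{correct} in $X\in\Omega$ if $X$ agrees with a ground state on $B(x,r_0)$.
Here $r_0\ge11$ is an absolute constant, fixed in \S\ref{sec:proofpeierls}.
The set of incorrect sites is $\Gamma(X)$.
\end{definition}

\subsection{Main result}

\begin{theorem}[close packings]\label{thm:packing}
For every lattice $\LL$ there is $D_0$ such that the following holds for all real $D\ge D_0$.
\begin{enumerate}
\item The maximal number of particles per unit volume is $1/v_h$. It is attained by a sublattice of $L$. The periodic configurations that attain it are exactly the periodic ground states.
\item There is $c_0=c_0(\LL,D)>0$ such that, if $X\in\Omega$ differs from $\omega\in\mathcal G$ at finitely many sites, then
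\begin{equation}\label{peierls}
\abs{\omega\setminus X}-\abs{X\setminus\omega}\ge c_0\abs{\Gamma(X)} .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}[crystallization]\label{thm:crystal}
Let $D\ge D_0$ and $\epsilon>0$.
There is $z_0$ such that, for every $z\ge z_0$, there are a ground state $\omega^*$ and a Gibbs measure $\mu$ with
\begin{equation}\label{order}
\mu(x\in X)\ge1-\epsilon\quad\text{for all }x\in\omega^*,\qquad
\mu(x\in X)\le\epsilon\quad\text{for all }x\in L\setminus\omega^* .
\end{equation}
\end{theorem}

For $\epsilon<1/2$, the measure $\mu$ is not invariant under the translations of $L$, so its translates give several Gibbs measures.
The Gibbs measure is unique at small fugacity by Dobrushin's criterion, so the model has a phase transition.

\begin{remark}[scope of the results]
We do not compute $D_0$, since Section \ref{sec:density} uses compactness.
The stacking $\omega^*$ minimizes an effective one-dimensional energy.
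We do not identify it, and we do not classify all Gibbs measures.
The threshold $z_0$ depends on $D$, so no claim is made about the continuum.
\end{remark}

We use the following terms throughout.
A function $f(x;X)$ is \emph{invariant} if $f(a\pm x;a\pm X)=f(x;X)$ for all $a\in L$.
It has \emph{modulus} $V$ if $\abs{f(x;X)-f(x;X')}\le V(r)$ whenever $X$ and $X'$ agree on $B(x,r)$.
The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Local density}\label{sec:density}

All constants in this section are absolute.

\subsection{The Hales-Ferguson inequality}

We use the proof of the Kepler conjecture in the following form.

\begin{theorem}[Hales, Ferguson]\label{thm:hales}
There is a function $w(x;X)$, defined for saturated packings $X$ and $x\in X$, with the following properties.
\begin{enumerate}
\item It is determined by the part of $X-x$ that lies in a fixed ball.
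\item If $X$ is periodic, then $\sum_{x\in X\cap Q}w(x;X)=\vol Q$.
\item $w\ge v_*$.
\item For every $\eta>0$ there is $c>0$ such that, if $w(x;X)\le v_*+c$, then twelve particles of $X$ lie within $\eta$ of an FCC or HCP kissing arrangement centered at $x$.
\end{enumerate}
\end{theorem}

In the notation of \cite{Ha05,FH}, where balls have radius $1$, one has $8w=(16\pi/3-\sigma)/(4\delta_{\rm oct})$, with $\sigma$ the score of the decomposition star.
Ties in the construction of the stars are broken in a translation-invariant way.
Items 1 and 2 say that the score is a local reapportionment of volume; see \cite[\S\S2, 4]{La02} and \cite[proof of Proposition 3.14]{FH}.
Items 3 and 4 come from \cite[Theorems 1.6 and 1.7]{Ha05}.
These state that the score, a continuous function on the compact space of decomposition stars, has maximum $8\,pt$, and that the neighbors of the center of a maximizing star form one of the two kissing arrangements.

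We measure the distortion of a packing by
\begin{equation}
\delta_r(x;X):=\inf_{P,F}\ \max_{p\in P\cap B(x,r)}\abs{F(p)-p},
\end{equation}
where $P$ is a Barlow packing and $F$ maps $P\cap B(x,r)$ to $X$.
If $X$ is saturated, then $\delta_r\le1$.
If $F$ moves points by less than $0.1$, then it is injective and its image contains $X\cap B(x,r-1)$, because $P$ has covering radius $1/\sqrt2$.

A packing in which every particle has one of the two kissing arrangements is a Barlow packing \cite[\S1.3]{Ha12}.
By Item 4 and compactness, for all $r$ and $\eta$ there are therefore $R$ and $c$ such that
\begin{equation}\label{compact}
w(y;X)\le v_*+c\ \text{ for all }y\in X\cap B(x,R)\quad\Longrightarrow\quad\delta_r(x;X)<\eta .
\end{equation}

\subsection{A local density with a linear dip}

The implication \eqref{compact} has no rate, whereas we need to detect distortions of size $h$.
We obtain a rate by mixing $w$ with a second way of sharing the volume.
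The local density of a particle is the inverse of the quantity $u$ below.

\begin{proposition}[local density]\label{prop:u}
There is a function $u(x;X)$, defined for saturated packings, invariant under translations and $x\mapsto-x$, and depending only on $X\cap B(x,r_1)$, such that the following holds for small $h$.
\begin{enumerate}
\item[(a)] $u\ge v_*$. If $X$ is periodic, then $\sum_{x\in X\cap Q}u(x;X)\le\vol Q$, with equality if $X$ is a stacking.
\item[(b)] For every $r$ there is $C_r$ such that
\begin{equation}
\delta_r(x;X)\le C_r\max_{y\in X\cap B(x,C_r)}\big(u(y;X)-v_*\big).
\end{equation}
\item[(c)] On a stacking, $c\,(v(\omega)-v_*)\le u(x;\omega)-v_*\le C\,(v(\omega)-v_*)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $\eta>0$.
A \emph{cell} of $X$ is the convex hull of four or six particles that lie within $\eta$ of the vertices of a regular unit tetrahedron or octahedron.
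These two solids are infinitesimally rigid and have $3k-6$ edges for $k$ vertices, so edge lengths are local coordinates for their shape.
At the regular shape, the partial derivatives of the volume are equal by symmetry and positive by homogeneity.
The edges of a cell $\Delta$ have lengths $l_e\ge1$.
Writing $\Delta_0$ for the regular solid, we conclude that
\begin{equation}\label{cell}
\vol\Delta-\vol\Delta_0\ge c\sum_e(l_e-1),
\end{equation}
and that $\Delta$ is within $C\sum_e(l_e-1)$ of a congruent copy of $\Delta_0$.

Call $x\in X$ \emph{good} if $\delta_{10}(x;X)<\eta$, and let $P,F$ witness this.
For small $\eta$, the cells of $X$ inside $B(x,5)$ are exactly those obtained by applying $F$ to the vertices of Delaunay cells of $P$.
They have disjoint interiors, since a face-to-face arrangement of simplicial polytopes stays so when its vertices are slightly moved.
Define
\begin{equation}
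w'(x):=\sum_{\Delta\ni x}\frac{\vol\Delta}{\text{number of vertices of }\Delta}
\end{equation}
if $x$ is good, and $w'(x):=0$ otherwise.
The cells that have a good vertex do not overlap, so $\sum_{x\in X\cap Q}w'(x)\le\vol Q$ for periodic $X$.
At a good particle, \eqref{cell} shows that $w'-v_*$ is at least $c$ times the total excess length of the edges of its cells.
On a stacking, every particle is good and $w'=v(\omega)$.

Next, take $R$ from \eqref{compact} with $r=10$, and spread the excess of $w$:
\begin{equation}
\bar w(x):=v_*+\sum_{y\in X\cap B(x,R)}\frac{w(y)-v_*}{\abs{X\cap B(y,R)}} .
\end{equation}
Then $\bar w$ has the same sum over $Q$ as $w$, and $\bar w-v_*\ge c\,(w-v_*)$.
By \eqref{compact}, $\bar w\ge v_*+c'$ at every particle that is not good, for some $c'>0$.
Choose $\alpha\in(0,1)$ with $\alpha(v_*+c')>v_*$.
Let $u$ be the average of $\alpha\bar w+(1-\alpha)w'$ over $(x;X)$ and $(-x;-X)$.
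Then $u\ge v_*+c$ at particles that are not good, while at good particles
\begin{equation}\label{ulower}
u-v_*\ge c\,(w-v_*)+(1-\alpha)(w'-v_*) .
\end{equation}
This proves (a) and the lower bound in (c).

For the upper bound in (c), note that the pattern of $\omega$ in $B(x,r_1)$ occurs in a periodic stacking with the same covolume and a bounded number of layers per period.
On that stacking, $u-v_*$ is non-negative, is constant on layers, and has mean $v(\omega)-v_*$.

For (b), let $m$ be the maximum on the right side.
Since $\delta_r\le1$, we may assume that $m$ is as small as we wish.
All particles in the large ball are then good, and \eqref{ulower} and \eqref{compact} give $\delta_{r+10}(x;X)<\eta$.
By \eqref{ulower} and \eqref{cell}, the corresponding map $F$ is within $Cm$ of a rigid motion on each Delaunay cell meeting $B(x,r+1)$.
The motions of two cells with a common triangular face differ by at most $Cm$ on that face, hence by at most $Cm$ nearby.
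These cells are connected through their faces, so $F$ is within $C_rm$ of a single rigid motion.
\end{proof}

In particular, $v_h\ge v_*$, and so
\begin{equation}\label{oh}
0\le v_h-v_*=o(h).
\end{equation}

\section{Peierls condition}\label{sec:peierls}

In this section, constants may depend on $\LL$, but not on $h$ unless we say so.

\subsection{Some useful lemmas}\label{sec:useful}

\begin{proof}[Proof of Lemma \ref{lem:tight}]
Let $b_1,b_2,b_3$ be the edges at a vertex of a regular unit tetrahedron, and let $O$ be a uniformly random rotation.
We claim that $(\lambda Ob_i)_{i\le3}$ equidistributes in $(\R^3/\LL)^3$ as $\lambda\to\infty$.
A non-trivial character takes the value $\exp(2\pi i\lambda\tr(OK))$ at this point, where $K=\sum_ib_ik_i^{T}\ne0$ and the $k_i$ are in the dual lattice.
The function $O\mapsto\tr(OK)$ is real-analytic on the connected manifold $SO(3)$ and has positive variance.
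Its critical set is therefore null, and its law is absolutely continuous.
The claim follows from the Riemann-Lebesgue lemma.

Take $\lambda=D+\kappa/2$.
For large $D$, some rotation brings each $\lambda Ob_i$ within $\kappa/4$ of a point of $\LL$.
These three points and the origin span a tetrahedron with edges in $[D,D+\kappa]$.
This proves the first item.

For the second, a face that generates $M$ is a translate of $\{0,a,b\}$ or of $\{0,-a,-b\}$.
The fourth vertex on the positive side is within $C\kappa_0h$ of $\pm\frac13(a+b)+\sqrt{2/3}\,\nu$, where $\nu$ is the unit normal.
Non-zero vectors of $L$ have length at least $ch$.
For small $\kappa_0$, there is thus at most one such vertex for each sign.
If both exist, call them $t$ and $t'$.
Then $3(t-t')-2(a+b)$ is a vector of $L$ of length at most $C\kappa_0h$, so it vanishes.
\end{proof}

The same use of integrality shows that small distortions are affine.

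\begin{lemma}\label{lem:exact}
For every $r$ there is $c_r>0$ such that, if $X\cap B(x,r+6)\subset L$ and $\delta_{r+5}(x;X)<c_rh$, then the packing $X$ agrees with a stacking on $B(x,r)$.
\end{lemma}

\begin{proof}
Let $P,F$ witness the bound, and let $p_0,\dots,p_3$ be the vertices of a tetrahedral cell of $P$ near $x$.
Every $p\in P\cap B(x,r+5)$ satisfies $3(p-p_0)=\sum_in_i(p_i-p_0)$ with integers $\abs{n_i}\le C(r+1)$.
Hence
\[
3\big(F(p)-F(p_0)\big)-\sum_in_i\big(F(p_i)-F(p_0)\big)
\]
is a vector of $L$ of length at most $C(r+1)c_rh$.
It vanishes if $c_r$ is small, so $F$ is the restriction of an affine map.
If also $2c_r\le\kappa_0$, then $F$ sends tetrahedral cells to tight tetrahedra.
The image layers that meet $B(x,r+1)$ are thus cosets of a layer lattice and differ by offsets.
Continuing the sequence of offsets in both directions gives the stacking.
\end{proof}

A function can have non-negative mean on every stacking without being non-negative on every layer.
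The next lemma repairs this by a current.
Its one-dimensional part is the Ma\~n\'e lemma of ergodic optimization; see \cite{Bo01}.
The additional point is that the current can be made to vanish on sublattices, where the direction of the layers is ambiguous.

\begin{lemma}[currents]\label{lem:current}
Let $\mathcal S$ be the set of stackings whose covolume is at most a given number.
Let $f(x;\omega)$, defined for $x\in\omega\in\mathcal S$, be invariant and bounded by $V(0)$, with a non-increasing modulus $V$ such that $\sum_kV(k)<\infty$.
Suppose that $f$ has non-negative mean on every periodic $\omega\in\mathcal S$.
Then there is a function $J(x,y;X)=-J(y,x;X)$, defined for contacts in arbitrary packings and invariant under the translations of $L$, such that
\begin{equation}\label{div}
f(x;\omega)\ge\sum_yJ(x,y;\omega)\qquad\text{for }x\in\omega\in\mathcal S .
\end{equation}
It is bounded by $\bar V(0)$ and has modulus $\bar V(r):=C\sum_{k\ge(r/C-C)_+}V(k)$, with $C$ absolute.
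\end{lemma}

\begin{proof}
Fix $M$, and index the layers so that $x$ is in layer $0$.
Then $f$ is a function of the sequence of offsets $\s\in T_M^{\Z}$.
It changes by at most $V_k:=V(k/2)$ if the entries with $\abs j\le k$ are kept fixed.
With $\sigma$ the shift, set
\begin{equation}
g(\s):=\inf_{n\ge0}\ \inf_{\s'}\Big(\sum_{-n<j\le0}f(\sigma^j\s')+\sum_{j\ge1}\big[f(\sigma^j\s')-f(\sigma^j\s)\big]\Big),
\end{equation}
where $s'_j=s_j$ for $j\ge1$.
The $j$th bracket is at most $V_{j-1}$ in absolute value.
The first sum is at least $-2\sum_kV_k$, by comparison with the periodic repetition of $(s'_{1-n},\dots,s'_0)$.
Taking $n=0$ and $\s'=\s$ gives $g\le0$, so $\abs g\le3\sum_kV_k$.

Suppose that $\s$ and $\tilde\s$ agree for $\abs j\le k$, and compare competitors that have the same entries for $j\le0$.
A term with $j\le k/2$ changes by at most $2V_{k-j}$, and a term with $j>k/2$ is at most $V_{j-1}$ in both.
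Thus $\abs{g(\s)-g(\tilde\s)}\le C\sum_{j\ge k/2-1}V_j$.

The shift of a competitor for $g(\sigma^{-1}\s)$ is a competitor for $g(\s)$, with $n+1$ in place of $n$, and its value is larger by $f(\s)$.
Hence
\begin{equation}\label{sub}
f(\s)\ge g(\s)-g(\sigma^{-1}\s).
\end{equation}
Inversion through $x$ replaces $\s$ by $\check\s=(s_{-j-1})_j$ and preserves $f$.
So the function $-g(\sigma^{-1}\check\s)$ also satisfies \eqref{sub}.
We replace $g$ by the average of the two, which vanishes on constant sequences.

Each particle has three contacts in each adjacent layer.
Set $J(x,y;\omega):=g(\s)/3$ if $y$ is in layer $1$, $J(x,y;\omega):=-g(\sigma^{-1}\s)/3$ if $y$ is in layer $-1$, and $J:=0$ within a layer.
This is antisymmetric and satisfies \eqref{div}.
It vanishes on translates of sublattices, so it does not depend on the choice of $M$.

To check the modulus, let $\omega,\omega'\in\mathcal S$ agree on $B(x,r)$.
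If $B(x,r-2)$ contains a twinned particle, they have the same layer lattice, and their sequences agree for $\abs j\le r-5$.
Otherwise, both sequences are constant for $\abs j\le r-5$, and both values of $J$ are within $\bar V(r)$ of zero.

Finally, let $x,y$ be in contact in an arbitrary packing $X\notin\mathcal S$.
Take the largest integer $k\ge2$ such that $X$ agrees with some $\omega\in\mathcal S$ on $B(\frac{x+y}2,k)$.
Let $J(x,y;X)$ be the average of the supremum and the infimum of $J(x,y;\omega)$ over these $\omega$, or $0$ if there is no such $k$.
If $X$ and $X'$ agree on $B(x,r)$, then either they give the same set of stackings, or all the stackings involved agree on $B(x,r-3)$.
The required properties are therefore preserved.
\end{proof}

The last lemma says that a thick defect-free shell has only one direction of layers.
Write $U_x(a,b):=\{y\in\R^3\mid a\le\abs{y-x}\le b\}$, which is a ball if $a\le0$.

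\begin{lemma}[extension]\label{lem:extension}
There is $C_1\ge1$, depending on $L$, such that the following holds for $R\ge-6$ and $R'\ge\max(C_1,2R)$.
If all sites of $U_x(R,C_1R')$ are correct in $X$, then $X$ agrees with a ground state on $U_x(R+6,R')$.
\end{lemma}

The proof is elementary and is given in Appendix \ref{app:extension}.
Since $\mathcal G$ is compact, the lemma shows that $\Gamma(X)=\emptyset$ if and only if $X\in\mathcal G$.

\subsection{Proof of Theorem \ref{thm:packing}}\label{sec:proofpeierls}

Let $\kappa\in(0,1)$ be a small constant, and let $\mathcal S$ consist of the stackings with $v(\omega)\le v_*+\kappa h$.
The constants below do not depend on $\kappa$.
On $\mathcal S$, the function $f:=u-v(\omega)$ has range $r_1$, is bounded by $C\kappa h$, and has mean zero on periodic stackings, by Proposition \ref{prop:u}.
Lemma \ref{lem:current} gives a current with $\abs J\le C\kappa h$ whose range is an absolute constant.
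We fix $r_0\ge11$ larger than this range and than $r_1$.

Let $X\in\Omega$ be periodic.
After enlarging the periods, add periodic orbits of points of $\R^3$ until we reach a saturated packing $Y\supset X$.
Call $x\in Y$ \emph{exact} if, on $B(x,r_0+1)$, both $X$ and $Y$ agree with a stacking.
Let $v(x)$ be the covolume of that stacking, and call $x$ \emph{fine} if $v(x)\le v_*+\kappa h$.
Partition $Y\cap Q$ into the fine particles $\mathcal F$, the other exact particles $\mathcal E$, and the non-exact particles $\mathcal N$.
By Proposition \ref{prop:u}(a),
\begin{equation}\label{split}
\vol Q-v_h\abs{X\cap Q}\ge\Sigma-(v_h-v_*)(\abs{\mathcal N}+\abs{\mathcal E})+\sum_{\mathcal F}(u-v)+\sum_{\mathcal F}(v-v_h),
\end{equation}
where $u=u(\cdot\,;Y)$ and
\begin{equation}
\Sigma:=v_h\abs{(Y\setminus X)\cap Q}+\sum_{\mathcal N\cup\mathcal E}(u-v_*).
\end{equation}

We first bound $\Sigma$.
Proposition \ref{prop:u}(c) gives $\Sigma\ge c\kappa h\abs{\mathcal E}$.
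If $x$ is not exact, then by Lemma \ref{lem:exact} and Proposition \ref{prop:u}(b), within distance $C$ of $x$ there is either a point of $Y\setminus X$ or a particle $y$ with $u(y)-v_*\ge ch$.
Fine particles have $u-v_*\le C\kappa h$, so $y$ is not fine if $\kappa$ is small.
Hence $\Sigma\ge ch\abs{\mathcal N}$, and therefore
\begin{equation}
\Sigma\ge ch(\abs{\mathcal N}+\kappa\abs{\mathcal E}).
\end{equation}

Next, sum \eqref{div} over $\mathcal F$.
Contacts between fine particles cancel.
Two exact particles in contact have the same covolume, so every remaining contact ends at a non-exact particle.
Thus $\sum_{\mathcal F}(u-v)\ge-C\kappa h\abs{\mathcal N}$.

We now choose $\kappa$ small, and then $h$ so small that, by \eqref{oh}, the two negative terms in \eqref{split} are at most half of $\Sigma$.
This gives
\begin{equation}
\vol Q-v_h\abs{X\cap Q}\ge ch(\abs{\mathcal N}+\kappa\abs{\mathcal E})+\sum_{\mathcal F}(v-v_h).
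\end{equation}
Covolumes are integer multiples of the covolume of $L$, so each term of the last sum is either zero or at least $ch^3$.
Every site is within distance $1$ of some $y\in Y$, and is correct if $y$ is fine with $v(y)=v_h$.
Therefore, for some $c(h)>0$,
\begin{equation}\label{periodic}
\vol Q-v_h\abs{X\cap Q}\ge c(h)\abs{\Gamma(X)\cap Q}.
\end{equation}

The part of any configuration in a large cube can be repeated periodically at the cost of a boundary layer, so its density is at most $1/v_h$.
A ground state with constant offsets and $p_0=0$ is a sublattice that attains this bound.
A periodic maximizer has $\Gamma(X)=\emptyset$ by \eqref{periodic}, so it is a ground state.

For \eqref{peierls}, take a periodic ground state that agrees with $\omega$ on a large ball around $X\triangle\omega$.
Perform the modification $\omega\to X$ once in each of its large period cells, and apply \eqref{periodic}.
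\qed

\section{Gaunt-Fisher configurations}\label{sec:GFc}

From now on, $D\ge D_0$ is fixed.
Constants may depend on $L$, but never on $z$, $n$ or the scale $R_0$ introduced below.

\subsection{Unique continuation}

Although $\mathcal G$ may be infinite, the correct part of a configuration carries no entropy of its own.

\begin{lemma}\label{lem:unique}
There is $r_2$ such that the following holds.
Suppose that $X,X'\in\Omega$ agree on $U_x(a,a+r_2)$, have the same set $\gamma$ of incorrect sites in $B(x,a+r_2)$, and agree within distance $r_2$ of $\gamma$.
Then they agree on $B(x,a)$.
\end{lemma}

\begin{proof}
Let $\xi$ be a linear form that is injective on $L$.
We first show that two ground states $\omega,\omega'$ that agree on $\{\xi>0\}$ are equal.
Let $M,M'$ be layer lattices for them.
Any two sites can be moved into $\{\xi>0\}$ by a common vector of $M'$, so $\omega'$ inherits the $M$-periodicity of $\omega$.
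Every coset of $M$ meets $\{\xi>0\}$, so $\omega=\omega'$.

By compactness, there is thus $r_2$ with the following property.
If two configurations have no incorrect sites in $B(y,r_2)$, and agree on the part of this ball where $\xi>\xi(y)$, then they agree at $y$.
If the lemma failed, the site of $(X\triangle X')\cap B(x,a)$ that maximizes $\xi$ would contradict this property.
\end{proof}

\subsection{Erasing defects}

For a large number $R_0$, define
\begin{equation}\label{scales}
R_{n+1}:=R_n^{3/2},\qquad\ell_n:=\frac{R_{n+1}}{100},\qquad\rho_n:=\frac{\ell_n}{10C_1},\qquad t_n:=\exp\big(-2^nR_0^{1/4}\big).
\end{equation}
As $R_0\to\infty$, we have $R_n/\rho_n\to0$ uniformly in $n$, and, since $3/2<2$,
\begin{equation}\label{small}
\sum_{n\ge0}\ell_n^6\sqrt{t_n}\to0 .
\end{equation}
The contours of \cite{JL18,HJ24} are called Gaunt-Fisher configurations (GFc's).
We keep this name for the following multi-scale variant.

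\begin{definition}[GFc]
A \emph{GFc of level $n$} of $X\in\Omega$ is a non-empty set $\gamma\subset\Gamma(X)$ of diameter at most $R_n$ whose distance to $\Gamma(X)\setminus\gamma$ exceeds $\ell_n$.
\end{definition}

Let $x\in\gamma$.
By Lemma \ref{lem:extension}, $X$ agrees with a ground state $\omega$ on $U_x(R_n+7,3\rho_n)$.
To \emph{erase} $\gamma$ is to replace $X$ by $\omega$ in $B(x,2R_n)$.
By Lemma \ref{lem:unique}, the result does not depend on $x$ or $\omega$.
It is a configuration whose set of incorrect sites is $\Gamma(X)\setminus\gamma$.
For every $x'\in\gamma$, it agrees with $\omega$ on $B(x',2\rho_n)$ and with $X$ outside $B(x',2R_n)$.
We say that $\omega$ \emph{fills} $\gamma$.

\section{High-fugacity analysis}\label{sec:high}

\subsection{Passing to a GFc model}

We sum out the GFc's one level at a time.
A GFc may have a large weight, because it may enclose a better stacking than the one around it.
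As in \cite{Za84,HZ98}, we postpone the summation of such GFc's.

We define, by induction on $n$, an energy $H_n$ on finite configurations and a class of \emph{removable} GFc's of level $n$.
We start from $H_0(X):=-\abs X\log z$.

\begin{definition}[stability]\label{def:stable}
For $\omega\in\mathcal G$ and $x\in L$, let $\mathcal P_n(x,\omega)$ be the set of $X\in\Omega$ that agree with $\omega$ outside $B(x,2R_n)$, satisfy $x\in\Gamma(X)$ and $\diam\Gamma(X)\le R_n$, and have no removable GFc of level less than $n$.
We say that $\omega$ is \emph{$n$-stable at $x$} if
\begin{equation}\label{stable}
\sum_{X\in\mathcal P_n(x,\omega)}e^{-H_n(X\cap B)+H_n(\omega\cap B)}\le t_n,\qquad B:=B(x,\rho_n).
\end{equation}
A GFc $\gamma$ of level $n$ is \emph{removable} if the ground state that fills it is $n$-stable at every $x\in\gamma$.
\end{definition}

By induction, stability depends only on $\omega\cap B(x,\rho_n)$, and removability depends only on the configuration within $3\rho_n$ of $\gamma$.
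Since a GFc of level $n$ is more than $\ell_n$ away from all other incorrect sites, we obtain the following.
\begin{itemize}
\item[(L)] Let $\gamma$ be a GFc of level $n$. Every GFc of level at most $n$ is contained in $\gamma$ or disjoint from it. Erasing $\gamma$ changes neither the list of those disjoint from it, nor their removability.
\end{itemize}

Let $e_n(X)$ be obtained by erasing all removable GFc's of level $n$, and set $\pi_n:=e_{n-1}\circ\dots\circ e_0$.
The value of $e_n(X)$ at a site depends only on $X$ within distance $2\ell_n$ of that site.
Let $\Omega_n$ be the set of finite configurations with no removable GFc of level less than $n$.
By (L), $e_n$ maps $\Omega_n$ to $\Omega_{n+1}$.

An \emph{insertion} $\iota$ of level $n$ in $Y$ is the inverse of an erasure.
More precisely, it turns $Y$ into a configuration $Y+\iota$ that has a removable GFc $\gamma_\iota$ of level $n$, which contains no removable GFc of lower level, and whose erasure returns $Y$.
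We identify $\iota$ with $\gamma_\iota$ together with the particles added and removed.
A finite $Y$ admits finitely many insertions.
A family $S$ of insertions is \emph{compatible} if the sets $\gamma_\iota$ are more than $\ell_n$ apart.
To complete the induction, we set, for every finite $Y$,
\begin{equation}\label{Hn}
e^{-H_{n+1}(Y)}:=\sum_{S\text{ compatible}}e^{-H_n(Y+S)} .
\end{equation}
We write $\mathbb P_Y$ for the probability measure on $S$ with these weights.

By (L), the preimages in $\Omega_n$ of $Y\in\Omega_{n+1}$ under $e_n$ are exactly the configurations $Y+S$.
Consequently,
\begin{equation}\label{fiber}
e^{-H_n(Y)}=\sum_{X\text{ finite}:\ \pi_n(X)=Y}z^{\abs X}\qquad\text{for }Y\in\Omega_n .
\end{equation}
All these definitions respect the translations of $L$ and inversion.

\subsection{Technical estimates}

We first show that the energies $H_n$ are nearly local.
This holds at every fugacity, because \eqref{stable} was built into the definitions.
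In place of a cluster expansion, we use a birth-and-death process, as in \cite{FFG01}.

\begin{proposition}\label{prop:local}
Let $R_0$ be large enough.
For all $z>0$ and $n\ge0$, there is an invariant function $\phi_n(y;Y)$, vanishing for $y\notin Y$, bounded by $\sqrt{t_n}$ and with modulus $\sqrt{t_n}\,e^{-r/\ell_n}$, such that
\begin{equation}
H_{n+1}(Y)=H_n(Y)+\sum_y\phi_n(y;Y).
\end{equation}
Moreover, for every site $x$,
\begin{equation}\label{rare}
\sum_{\iota:\ x\in\gamma_\iota}\mathbb P_Y(\iota\in S)\le3t_n .
\end{equation}
\end{proposition}

\begin{proof}
Assume the result at the levels $m<n$.
Let $Y,Y'$ agree on $B(x,r)$ with $r\ge\rho_n$, and apply to both the same modification $\iota$ inside $B(x,2R_n)$.
Write $\Delta H_n(Y):=H_n(Y+\iota)-H_n(Y)$.
The four terms that a site $y$ contributes to $\Delta H_n(Y)-\Delta H_n(Y')$ can be paired in two ways, which gives
\begin{equation}\label{mixed}
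\abs{\Delta H_n(Y)-\Delta H_n(Y')}\le\sum_{m<n}\sum_{y\in L}2e^{-\max(\abs{y-x}-2R_n,\ r-\abs{y-x})/\ell_m}\le Cnr^3e^{-r/(3\ell_{n-1})}\le e^{-3r/\ell_n}.
\end{equation}
(For $n=0$ the left side vanishes.)

Let $\lambda(\iota\mid Y):=e^{-\Delta H_n(Y)}$ if $\iota$ is an insertion in $Y$, and $\lambda(\iota\mid Y):=0$ otherwise.
If some insertion has $x\in\gamma_\iota$, then $Y$ agrees on $B(x,2\rho_n)$ with a ground state $\omega$ that is $n$-stable at $x$.
The map $\iota\mapsto\omega+\iota$ embeds these insertions in $\mathcal P_n(x,\omega)$.
By \eqref{stable} and \eqref{mixed},
\begin{equation}\label{rate}
\sum_{\iota:\ x\in\gamma_\iota}\lambda(\iota\mid Y)\le3t_n .
\end{equation}
The list of these insertions depends only on $Y\cap B(x,2\ell_n)$.
Hence, for all $r\ge0$, if $Y,Y'$ agree on $B(x,r)$, then
\begin{equation}\label{ratediff}
\sum_{\iota:\ x\in\gamma_\iota}\abs{\lambda(\iota\mid Y)-\lambda(\iota\mid Y')}\le Ct_ne^{-3r/\ell_n}.
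\end{equation}

For $\theta\in(0,1]$, let $\mathbb P_{Y,\theta}$ have weights $\theta^{\abs S}e^{-H_n(Y+S)}$.
It is the reversible measure of the chain in which each element of $S$ dies at rate $1$ and $\iota$ is born at rate $\theta\lambda(\iota\mid Y+S)$.
In particular, $\mathbb P_{Y,\theta}(\iota\in S)=\theta\,\mathbb E_{Y,\theta}\lambda(\iota\mid Y+S)$, so \eqref{rate} implies \eqref{rare}.
Let $N_\iota\ne\emptyset$ be the set of particles of $Y$ within distance $1$ of $\gamma_\iota$, and define
\begin{equation}
\phi_n(y;Y):=-\sum_{\iota:\ y\in N_\iota}\frac1{\abs{N_\iota}}\int_0^1\mathbb P_{Y,\theta}(\iota\in S)\,\frac{d\theta}\theta .
\end{equation}
Differentiating the logarithm of the partition function in $\theta$ shows that $\sum_y\phi_n=H_{n+1}-H_n$.
By \eqref{rate}, $\abs{\phi_n}\le Ct_n$.

Now let $Y,Y'$ agree on $B(y,r)$.
Couple the two chains so that births and deaths occur jointly at the largest possible rate, and consider a stationary state $(S,S')$ of the coupling.
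Let $q(x)$ be the expected number of $\iota\in S\triangle S'$ with $x\in\gamma_\iota$.
A discrepancy disappears at rate at least $1$, and appears at rate at most $\theta\abs{\lambda(\iota\mid Y+S)-\lambda(\iota\mid Y'+S')}$.
The configurations $Y+S$ and $Y'+S'$ differ only outside $B(y,r)$ or within $2R_n$ of a discrepancy.
So \eqref{ratediff} gives
\begin{equation}
q(x)\le C\theta t_n\Big(e^{-3(r-\abs{x-y})_+/\ell_n}+\sum_{x'}q(x')e^{-3\abs{x-x'}/\ell_n}\Big).
\end{equation}
The finite number $\bar q:=\max_xq(x)e^{(r-\abs{x-y})_+/\ell_n}$ therefore satisfies $\bar q\le C\theta t_n(1+C\ell_n^3\bar q)$.
By \eqref{small}, $\bar q\le C\theta t_n$.
For $r\ge2R_n$, the sets $N_\iota$ containing $y$ are the same in $Y$ and $Y'$, and we obtain $\abs{\phi_n(y;Y)-\phi_n(y;Y')}\le Ct_ne^{-r/\ell_n}$.
For $r<2R_n$, this follows from $\abs{\phi_n}\le Ct_n$.
Finally, $Ct_n\le\sqrt{t_n}$ for large $R_0$.
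\end{proof}

We can now single out the stacking $\omega^*$.
Extend each $\phi_n$ to $\Omega$ by continuity, and set $\phi:=\sum_n\phi_n$.
By \eqref{small}, $\abs\phi\le1$ and $\phi$ has modulus $(1+r)^{-6}$.
Let $\phi_*$ be the infimum of the mean of $\phi$ over the particles of a periodic ground state.
Apply Lemma \ref{lem:current} to $\phi-\phi_*$ on $\mathcal G$, and define the \emph{excess}
\begin{equation}
A(y;X):=\phi(y;X)-\phi_*-\sum_{y'}J(y,y';X)\quad\text{for }y\in X,
\end{equation}
with $A(y;X):=0$ for $y\notin X$.
It is bounded, has modulus $C(1+r)^{-5}$, and is non-negative on ground states.

By Lemma \ref{lem:extension}, if $y$ is at a large distance $d$ from $\Gamma(X)$, then $X$ agrees with a ground state on $B(y,cd)$.
Hence $A(y;X)\ge-C(1+d)^{-5}$ for all $y$, and the negative part of $A$ satisfies
\begin{equation}\label{negative}
\sum_yA^-(y;X)\le C\abs{\Gamma(X)} .
\end{equation}

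There are periodic ground states on which the mean of $A$ is arbitrarily small.
They contain arbitrarily long runs of layers on which $A$ is arbitrarily small.
By compactness, there is $\omega^*\in\mathcal G$ such that
\begin{equation}\label{omegastar}
A(y;\omega^*)=0\quad\text{for all }y .
\end{equation}

The central estimate is that instability can only be caused by excess.

\begin{proposition}\label{prop:stable}
Let $R_0$ be large enough, and then let $z$ be large enough.
For all $n$, $x$ and $\omega\in\mathcal G$, if
\begin{equation}\label{hyp}
\sum_{y\in B(x,4R_n)}A(y;\omega)\le1,
\end{equation}
then $\omega$ is $n$-stable at $x$.
\end{proposition}

\begin{proof}
We argue by induction on $n$.
Let $X\in\mathcal P_n(x,\omega)$ and $\gamma:=\Gamma(X)$.
Let $E:=H_n(X\cap B)-H_n(\omega\cap B)$ be the energy in \eqref{stable}, and set $\tau:=2R_0^{1/4}$.

\medskip\noindent\emph{Step 1: the energy.}
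Let $k:=\abs{\omega\setminus X}-\abs{X\setminus\omega}$.
By \eqref{mixed}, removing the truncation to $B$ changes $E$ by at most $1$.
Adding the terms $\phi_m$ with $m\ge n$ changes it by at most $\sum_{m\ge n}C\ell_m^3\sqrt{t_m}\le1$.
Thus
\begin{equation}
E\ge k\log z+\sum_y\big[\phi(y;X)-\phi(y;\omega)\big]-2=k(\log z-\phi_*)+\sum_y\big[A(y;X)-A(y;\omega)\big]-2 .
\end{equation}
The currents cancel here because their difference is antisymmetric and absolutely summable.
The sites outside $B(x,4R_n)$ contribute at most $1$ in absolute value.
By \eqref{peierls}, \eqref{negative} and \eqref{hyp},
\begin{equation}\label{step1}
E\ge\tau\abs\gamma+\sum_{y\in B(x,4R_n)}A^+(y;X)-4,
\end{equation}
provided that
\begin{equation}\label{z0}
c_0(\log z-1)\ge\tau+C .
\end{equation}

\medskip\noindent\emph{Step 2: the cost of postponed GFc's.}
Let $\gamma'$ be a GFc of $X$ of level $m<n$, filled by $\omega'$.
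It is not removable, so $\omega'$ fails to be $m$-stable at some $x'\in\gamma'$.
By the induction hypothesis, the excess of $\omega'$ in $B(x',4R_m)$ is more than $1$.

The excess of $\omega'$ is periodic under its layer lattice.
The shell $U_{x'}(\rho_m/2,\rho_m)$ contains at least $c\rho_m^2/R_m^2\ge cR_m$ disjoint translates of $B(x',4R_m)$ by this lattice.
Moreover, $X$ agrees with $\omega'$ within distance $\rho_m/4$ of the shell.
Hence
\begin{equation}
\sum_{y\in U_{x'}(\rho_m/2,\rho_m)}A^+(y;X)\ge cR_m-C\rho_m^{-2}\ge\tau2^{m+1}.
\end{equation}
The points of this shell are at distance between $\rho_m/4$ and $\rho_m$ from $\gamma$, and their nearest incorrect site is in $\gamma'$.
So the shells of all these GFc's, at all levels, are disjoint.
They lie in $B(x,4R_n)$.
Writing $I_m$ for the number of GFc's of $X$ of level $m$, which depends only on $\gamma$, we obtain
\begin{equation}\label{step2}
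E\ge\tau K(\gamma)-4,\qquad K(\gamma):=\abs\gamma+\sum_{m<n}2^{m+1}I_m .
\end{equation}

\medskip\noindent\emph{Step 3: the entropy.}
Let $N_m$ be the least number of parts in a partition of $\gamma$ into sets of diameter at most $R_m$.
In an optimal partition, join two parts if they are within distance $\ell_m$.
Isolated parts are GFc's of level $m$.
The others can be grouped into stars of at least two parts, since every graph without isolated vertices has a spanning forest of such stars.
A star has diameter at most $3R_m+2\ell_m\le R_{m+1}$.
Thus $N_{m+1}\le N_m/2+I_m$, and, with $K=K(\gamma)$,
\begin{equation}
N_m\le2^{-m}K\quad\text{for }0\le m\le n .
\end{equation}
In particular, $K\ge2^n$.

To count the sets $\gamma$ with a given $K$, set $\gamma_n:=\{x\}$ and $\gamma_{-1}:=\gamma$.
For $0\le m<n$, let $\gamma_m$ contain one point from each part of an optimal partition at level $m$.
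Then $\gamma_m$ has at most $2^{-m}K$ points, all within $R_{m+1}$ of $\gamma_{m+1}$.
Given $\gamma_{m+1}$, they are chosen among at most $CR_{m+1}^32^{-m}K$ sites, in at most $(CR_{m+1}^3)^{2^{-m}K}$ ways.
Since $\log R_m=(3/2)^m\log R_0$, there are at most $e^{CK\log R_0}$ sets $\gamma$.

By Lemma \ref{lem:unique}, $X$ is determined by $\gamma$ and by its restriction to the $r_2$-neighborhood of $\gamma$.
So each $\gamma$ comes from at most $e^{CK}$ configurations.
By \eqref{step2}, the sum in \eqref{stable} is at most
\[
e^4\sum_{K\ge2^n}e^{-(\tau-C\log R_0)K}\le e^{-\tau2^n/2}=t_n .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:crystal}}

By \eqref{omegastar} and Proposition \ref{prop:stable}, $\omega^*$ is stable at every site and every level.

Let $Y_N:=\omega^*\cap B(0,R_{N+1})$.
Its incorrect sites are at distance at least $R_{N+1}-r_0$ from the origin, and include all sites at distance more than $R_{N+1}+1$.
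So it has no GFc at any level, and $Y_N\in\Omega_N$.
Let $\mu_N$ be the probability measure proportional to $z^{\abs X}$ on the finite configurations with $\pi_N(X)=Y_N$, and let $\mu$ be a limit point of $\mu_N$ as $N\to\infty$.

By \eqref{fiber}, for $n<N$ and given $\pi_{n+1}(X)=Y$, we have $\pi_n(X)=Y+S$ with $S$ distributed according to $\mathbb P_Y$.
Summing \eqref{rare} over sites and over the levels $n\ge m$, we find that, for fixed $m$ and $x$ and large $N$,
\begin{equation}\label{close}
\mu_N\big(\pi_m(X)\text{ and }\omega^*\text{ differ on }B(x,10\ell_m)\big)\le\epsilon_m:=C\sum_{n\ge m}\ell_n^3t_n .
\end{equation}
By \eqref{small}, we can choose $R_0$ so that $\epsilon_0\le\epsilon$.
The case $m=0$ then gives \eqref{order}.

It remains to show that $\mu$ is a Gibbs measure, that is, that the constraint $\pi_N(X)=Y_N$ is not felt locally.
Let $W$ be finite, and let $m$ be so large that $W\subset B(0,R_m/10)$.
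Take $N>m$ and $X$ in the support of $\mu_N$ such that $Y:=\pi_m(X)$ agrees with $\omega^*$ on $B(0,10\ell_m)$.
Let $X'\in\Omega$ agree with $X$ outside $W$, and set $Y':=\pi_m(X')$.

The map $\pi_m$ has range at most $\sum_{n<m}2\ell_n\le R_m/10$, so $Y'$ agrees with $Y$ outside $B(0,R_m/5)$.
The set $\gamma:=\Gamma(Y')\cap B(0,9\ell_m)$ is thus contained in $B(0,R_m/4)$.
If $\gamma$ is empty, then $Y'=Y$ by Lemma \ref{lem:unique}.
Otherwise, $\gamma$ is a GFc of level $m$ that is filled by $\omega^*$.
It is therefore removable, and its erasure gives $Y$.
In both cases $e_m(Y')=e_m(Y)$, by (L), and so $\pi_N(X')=Y_N$.

Thus, with $\mu_N$-probability at least $1-\epsilon_m$, every allowed completion of $X\setminus W$ is in the support of $\mu_N$.
On this event, the conditional law in $W$ is exactly the Gibbs one.
The Gibbs conditional law depends on finitely many sites, so we may let $N\to\infty$ and then $m\to\infty$.
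This shows that $\mu$ is a Gibbs measure.
\qed

\section{Examples}\label{sec:examples}

\subsection{The cubic lattice}

On $\Z^3$, the model depends only on the integer $\lceil D^2\rceil$, so Theorems \ref{thm:packing} and \ref{thm:crystal} cover all but finitely many models.
For these, the maximal fraction of occupied sites is $1/(6V_D)$, where $V_D$ is the least volume of a tetrahedron with integer vertices and edge lengths in $[D,D+\kappa_0]$.
This is the three-dimensional counterpart of the minimal triangles of \cite{MSS19}.
Sliding, in the sense of a failure of the Peierls bound, occurs for at most finitely many integers $D^2$.

\subsection{The diameters $D^2=2q^2$}

In this case $\Z^3$ contains the regular tetrahedron spanned by $q(1,1,0)$, $q(1,0,1)$ and $q(0,1,1)$, and $D$ need not be large.
Call only the regular tetrahedra tight.
Then $v_h=v_*$, and $\mathcal G$ consists of the Barlow packings contained in $L$.

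The Peierls bound for these diameters is due to \cite{MSS21}.
In our notation, it follows from
\[
\vol Q-v_*\abs{X\cap Q}\ge v_*\abs{(Y\setminus X)\cap Q}+\sum_{Y\cap Q}(u-v_*).
\]
Indeed, away from $Y\setminus X$, the function $u$ takes finitely many values.
By Proposition \ref{prop:u}(b), every incorrect site is within a bounded distance of a point of $Y\setminus X$ or of a particle with $u>v_*$.
Sections \ref{sec:GFc} and \ref{sec:high} use only \eqref{peierls} and Lemmas \ref{lem:current} and \ref{lem:extension}, so Theorem \ref{thm:crystal} holds for every $q\ge1$.

If $3\mid q$, the layer spanned by the first two vectors above has the second offset $\frac q3(-4,1,1)$, and $\mathcal G$ is uncountable.
It is conjectured in \cite{MSS23} that HCP stackings are selected in this case.
Our result shows that some stacking is selected, starting from $D^2=18$, and leaves its identity open.

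\appendix

\section{Proof of Lemma \ref{lem:extension}}\label{app:extension}

Set $U_1:=U_x(R+1,C_1R'-1)$ and $U_2:=U_x(R+6,2R')$.
Every point $y\in U_1$ is within distance $1$ of a correct site, so $X$ agrees with a ground state $\omega_y$ on $B(y,10)$.
We will use that $U_1$ and $U_2$ are connected, as are their intersections with any plane.
Let $\mathcal T$ be the set of twinned particles of $X$ within distance $5$ of $U_2$.

\medskip\noindent\emph{Step 1: the layers of the particles in $\mathcal T$ are parallel.}
Let $p\in\mathcal T$ have layer lattice $M$.
For $y\in U_1$ in the plane of $p+M$, consider the statement that $(p+M)\cap B(y,3)$ consists of twinned particles of $X$ with layer lattice $M$.
It holds at $y=p$.
It passes from $y$ to any $y'$ within distance $1$, because in $\omega_{y'}$ the whole layer of a twinned particle is twinned.
It therefore holds for all such $y$.

Suppose that two particles of $\mathcal T$ had non-parallel layers.
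There are finitely many layer lattices, so the line common to the two planes passes within $CR'$ of $x$.
For large $C_1$, it contains a point $y\in U_1$.
Then $\omega_y$ has twinned particles with different layer lattices, which is impossible.

\medskip\noindent\emph{Step 2: one layer lattice serves everywhere.}
If $\mathcal T\ne\emptyset$, let $M$ be the layer lattice of some $p\in\mathcal T$, and let $y_0\in U_2$ be within distance $5$ of $p$.
Otherwise, take any $y_0\in U_2$, and let $M$ be a layer lattice of $\omega_{y_0}$.
We claim that, for every $y\in U_2$, $X$ agrees on $B(y,2)$ with a ground state that has layer lattice $M$.

This holds at $y_0$.
Assume it at $y$, and let $\abs{y'-y}\le1/2$.
The particle nearest to $y$ has the six shortest vectors of $M$ among its contact vectors.
If $\omega_y$ has a twinned particle in $B(y,5)$, then its layers are parallel to $M$ by Step 1.
The contact vectors parallel to the layers generate the layer lattice, which is therefore $M$.
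If it has none, then $\omega_y$ agrees on $B(y,3)$ with a ground state that is a translate of a sublattice.
The six vectors are contact vectors of this sublattice, so $M$ is one of its four layer lattices.
In both cases the claim holds at $y'$.

\medskip\noindent\emph{Step 3: assembling the ground state.}
By Step 2 and the connectedness of plane sections, the points of a coset of $M$ in $U_2$ are either all occupied or all empty.
Consider a segment normal to $M$, of length $3R'$, whose midpoint is $x+b$ with $b$ parallel to the plane of $M$ and $\abs b=R'$.
For large $C_1$, its $2$-neighborhood lies in $U_2$.
Applying Step 2 along it shows that consecutive occupied cosets differ by offsets in $T_M$, at all heights within $R'+2$ of $x$.
Continuing this sequence of offsets gives a ground state that agrees with $X$ on $U_x(R+6,R')$.
\qed

\section{Summary of the constants}

The constants are chosen in the following order.
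\begin{enumerate}
\item The numbers $\eta$, $\alpha$, $r_1$ of Proposition \ref{prop:u} and the radius $r_0$ are absolute.
\item The numbers $\kappa_0$, $\kappa$ and $D_0$ are chosen in this order, and depend only on $\LL$.
\item Once $D\ge D_0$ is fixed, it determines $c_0$ in \eqref{peierls}, $C_1$ in Lemma \ref{lem:extension} and $r_2$ in Lemma \ref{lem:unique}.
\item The scale $R_0$ is taken large in terms of these and of $\epsilon$. It determines all the scales in \eqref{scales}.
\item The threshold $z_0$ is then given by \eqref{z0}. Only $\phi$, the excess $A$, the notion of stability and $\omega^*$ depend on $z$, and the bounds we use on them do not.
\end{enumerate}

\end{document}
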